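\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}

\begin{document}

\begin{center}
{\LARGE\textbf{On Exotic Lagrangian Tori in $\R^6$\\[4pt] and Their Mirror Curves}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We show that every curve in $(\C^*)^2$ obtained from a line by mutations is the zero set of the superpotential of a monotone Lagrangian torus in $\R^6$. In particular, the Newton polygons of such tori can have any number of sides. The tori are fibers of six-dimensional almost toric fibrations whose nodes are created by an h-principle.
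\end{abstract}

\tableofcontents

\section{Introduction}

The simplest monotone Lagrangian tori in $\C^n$ are the products of circles of equal area. Chekanov \cite{Ch} found the first examples that are not Hamiltonian isotopic to these, and Chekanov and Schlenk \cite{CS} found more. Since the work of Eliashberg and Polterovich \cite{EP}, a standard way to tell such tori apart has been to count the Maslov index 2 holomorphic discs they bound. The counts are the coefficients of a Laurent polynomial, the \emph{superpotential}. It is then natural to ask which Laurent polynomials occur.

For $\CP^2$, Galkin and Usnich \cite{GU} predicted that every polynomial obtained from the superpotential of the Clifford torus by birational substitutions called \emph{mutations} should occur. Vianna constructed the first new torus on this list in \cite{V1}, and the remaining ones in \cite{V2}, by sliding the nodes of an almost toric fibration. He treated del Pezzo surfaces in \cite{V3}. Pascaleff and Tonkonog \cite{PT} proved that sliding a node across the monotone fiber mutates its superpotential; see also \cite{VW}.

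Less is known in dimension six. Auroux \cite{A2} found infinitely many monotone tori in $\R^6$ using a conic fibration. Other infinite families come from symplectic reduction, for instance by lifting Vianna's tori; see \cite{Br}, and \cite{CHW} for projective spaces. These constructions realize very special mutations, and in all the examples in $\R^6$ known to us the Newton polygon has at most three vertices. The algebra suggests many more tori. The Clifford superpotential of $\CP^2$ can be mutated in three directions, while that of the product torus in $\R^6$ can be mutated in infinitely many, and so can each of its mutations.

In this paper we prove the analogue of the Galkin--Usnich prediction for $\R^6$. In a suitable basis of $H_1(L)$, the superpotential of a monotone torus $L\subset\R^6$ has the form $zF(x,y)$. We call $\{F=0\}\subset(\C^*)^2$ the \emph{mirror curve} of $L$. The mirror curve of the product torus is the line $1+x+y=0$.

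\begin{definition}\label{def:rect}
An irreducible curve in $(\C^*)^2$ is \emph{rectifiable} if it is the strict transform of the line $1+x+y=0$ under an element of the group of birational maps generated by $GL(2,\Z)$ and the mutation $(x,y)\mapsto(x,y(1+x))$.
\end{definition}

\begin{theorem}\label{main}
For every rectifiable curve $C$ there is a monotone Lagrangian torus in $\R^6$, Lagrangian isotopic to a product torus, whose superpotential is $zF(x,y)$ with $F$ an irreducible equation of $C$. Curves that are not related by $GL(2,\Z)$ give tori that are not related by any symplectomorphism of $\R^6$.
\end{theorem}

\begin{corollary}\label{cor}
For every $d\geq3$ there is a monotone torus in $\R^6$ whose superpotential has a Newton polygon with $d$ sides. For every $n\ge3$, the iterated pyramid over this polygon is the Newton polytope of a monotone torus in $\R^{2n}$.
\end{corollary}

For example, there is a torus bounding six families of discs, with superpotential
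\[
z_1(1+x)^2+z_2(1+x)+z_3,\qquad x=z_1z_3/z_2^2 .
\]
Up to conventions, the equations of rectifiable curves are the irreducible members of the class of \emph{0-mutable polynomials}. Corti, Filip and Petracci \cite{CFP} introduced that class to describe, conjecturally, the smoothings of Gorenstein toric threefold singularities. Theorem \ref{main} accounts for every irreducible mirror curve that mutation can produce (Remark \ref{rem:opt}). We do not prove that all monotone tori in $\R^6$ arise from mutations, nor that a torus is determined by its superpotential.

The proof rests on a difference between dimensions four and six. In dimension four a node comes with a Lagrangian disc, and such discs are scarce. In dimension six it comes with a Lagrangian solid torus. We obtain solid tori as thin circle bundles over \emph{isotropic} discs, which are subcritical and obey an h-principle. This lets us put as many nodes as we like, in any directions, into a fibration on an open subset of $\C^3$. The resulting mutations are still detected by holomorphic discs, because the thin circles have the same area as the discs being counted.

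Several ingredients have earlier sources. Nodal trades and slides are due to Symington \cite{Sy}. Shende, Treumann and Williams \cite{STW} create prescribed mutations of a surface by attaching handles to its cotangent bundle, which changes the ambient manifold. Auroux \cite{A2} uses a third complex direction to fit many nodes, all in one direction, into $\C^3$. Our algebraic bookkeeping follows the description of mutations by blow-ups in \cite{GHK}.

The paper is organized as follows. Section \ref{sec:alg} reviews superpotentials, the basic example of wall-crossing, and the algebra of mutations. Section \ref{sec:atf} sets up base diagrams and nodal slides in dimension six and proves the wall-crossing formula. In section \ref{sec:nodes} we create the nodes. In section \ref{sec:tori} we prove Theorem \ref{main} and Corollary \ref{cor}. Section \ref{sec:pred} states a prediction for arbitrary monotone tori in $\R^6$.

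\section{Motivation: superpotentials and mutations}\label{sec:alg}

Let $\lambda$ be the standard primitive of the symplectic form $\omega$ on $\C^3$. The \emph{action} of a class $\beta\in H_1(L)$ is $\int_\beta\lambda$. A Lagrangian torus $L$ is monotone if its action class is $a/2$ times its Maslov class, for some $a>0$. We always give $L$ the spin structure of a translation invariant framing. The superpotential is
\[
W_L=\sum_\beta n_\beta z^\beta\in\Z[H_1(L)],
\]
where $n_\beta$ is the signed count of Maslov index 2 holomorphic discs with boundary in the class $\beta$ through a generic point of $L$. It does not depend on the almost complex structure, and it is preserved by symplectomorphisms \cite{EP,V1}. The product torus has superpotential $W_0=z_1+z_2+z_3$ \cite{Cho}.

Set $N=\Z^3$, $e=(1,1,1)\in N^*$ and $K=\ker e$. We identify $H_1(L)$ with $N$ in such a way that the Maslov class is $2e$. Then $W_L$ is a monomial times an element of $\Z[K]$, and the mirror curve lies in $\mathrm{Hom}(K,\C^*)$.

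For a primitive $k\in K$ and $\varphi\in N^*$ with $\varphi(k)=0$, the \emph{mutation} $\sigma_{\varphi,k}$ is the automorphism of $\Z[N][(1+z^k)^{-1}]$ given by
\[
\sigma_{\varphi,k}(z^\beta)=z^\beta(1+z^k)^{\varphi(\beta)};
\]
compare \cite{GU,ACGK}. Changing the sign of $k$ changes it by a linear map:
\begin{equation}\label{eq:T}
\sigma_{\varphi,k}=T\circ\sigma_{\varphi,-k},\qquad T(\beta)=\beta+\varphi(\beta)k .
\end{equation}
We call $\varphi$ a \emph{type} if its restriction $v=\varphi|_K$ is primitive, and we call $v$ its \emph{direction}. The direction determines $k$ up to sign. On $\mathrm{Hom}(K,\C^*)$ the mutation depends only on $v$ and $k$, and in a suitable basis it is the map in Definition \ref{def:rect}.

\subsection{A motivating example}\label{ex}

The following is the example of \cite[\S5]{A1}, as presented in \cite[\S2]{V1}, multiplied by $T^*S^1$. Let $Y=\C^2\times T^*S^1$. It carries an action of $T^2$, generated by a circle $k$ acting on $\C^2$ by $(e^{i\theta}u_1,e^{-i\theta}u_2)$ and a circle $s$ rotating $S^1$. The moment map is $(m,t)$, where $m=\pi|u_1|^2-\pi|u_2|^2$ and $t$ is the cotangent coordinate.

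The functions $m$, $t$ and $w=u_1u_2$ identify $Y/T^2$ with $\R^2\times\C$. So each \emph{reduced surface}, meaning each level of $(m,t)$ in the quotient, is a copy of the $w$-plane. The non-free orbits are the points $w=0$ on the levels with $m=0$. We call them \emph{marked points}. An embedded circle in a reduced surface that misses the marked point lifts to a Lagrangian torus.

On the level $m=t=0$, the circle $\pi|w|=a$ lifts to the product $L_0$ of a Clifford torus with the zero section. Its homology has a basis $\beta_1,\beta_2,s$, with $k=\beta_1-\beta_2$. A circle that encloses the same area but does not surround $0$ lifts to the product $L_0'$ of a Chekanov torus with the zero section.

We can join $L_0$ to $L_0'$ by moving to a level with $m>0$, pulling the circle across $w=0$, and returning. This gives the \emph{positive identification} of $H_1(L_0')$ with $H_1(L_0)$. Using $m<0$ gives the \emph{negative identification}. In the positive identification
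\begin{equation}\label{eq:model}
W_{L_0}=z^{\beta_1}+z^{\beta_2},\qquad W_{L_0'}=z^{\beta_2},
\end{equation}
and in the negative one $W_{L_0'}=z^{\beta_1}$.

Moving the circle of $L_0$ towards the marked point changes the actions in the direction $\varphi=(-1,-1,0)$. With this $\varphi$, equation \eqref{eq:model} reads $W_{L_0'}=\sigma_{\varphi,k}W_{L_0}$. The two identifications differ by the map $T$ of \eqref{eq:T}.

\subsection{Orders of vanishing}

Replacing $\varphi$ by $\varphi+e$ multiplies $\sigma_{\varphi,k}W_L$ by $1+z^k$. The following valuations tell us which lift of a direction introduces no such factor.

Let $\psi\in N^*$ be nonzero on $K$, and let $h$ generate $K\cap\ker\psi$. For a rational function $f$, let $\nu_\psi(f)$ be the order of vanishing of $\sigma_{\psi,h}f$ along $\{1+z^h=0\}$. By \eqref{eq:T} this does not depend on the sign of $h$. We have $\nu_\psi(z^\beta)=\psi(\beta)$ and $\nu_\psi(1+z^h)=1$.

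Suppose that $f=\sum_j f_j$ is a Laurent polynomial, where $f_j$ collects the monomials with $\psi=j$. The terms $f_j(1+z^h)^j$ cannot cancel each other, so
\begin{equation}\label{eq:nu}
\nu_\psi(f)=\min_j\big(j+\mathrm{ord}_{1+z^h}f_j\big).
\end{equation}

\begin{lemma}\label{lem:nu}
If $\psi(k)>0$, then $\nu_\psi(\sigma_{\varphi,k}f)=\nu_\psi(f)$ for every $f\in\Z[N][(1+z^k)^{-1}]$.
\end{lemma}

\begin{proof}
Write $\nu=\nu_\psi$ and $\sigma=\sigma_{\varphi,k}$. Since $\nu(z^k)\geq1$, every integer power of $1+z^k$ has the form $1+g$ with $\nu(g)\geq1$. Hence $\nu(\sigma z^\beta)=\psi(\beta)$, and
\[
\nu\big(\sigma(1+z^h)\big)=\nu(1+z^h+z^hg)\geq1 .
\]
By \eqref{eq:nu}, a Laurent polynomial $f$ is a linear combination of terms $z^\beta(1+z^h)^i$ with $i\geq0$ and $\psi(\beta)+i\geq\nu(f)$. Therefore $\nu(\sigma f)\geq\nu(f)$. This extends to the localization, because $1+z^k$ is fixed by $\sigma$ and has valuation $0$. The same inequality for $\sigma^{-1}=\sigma_{-\varphi,k}$ gives equality.
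\end{proof}

Each direction $v$ has a unique lift $\varphi_v\in N^*$ whose smallest entry is $0$. We call $v$ \emph{special} if $\varphi_v$ is a standard basis vector. Otherwise $\varphi_v$ has exactly one zero entry. Formula \eqref{eq:nu} gives, for all $j\geq1$,
\begin{equation}\label{eq:init}
\nu_{j\varphi_v}(W_0)=0\ \text{ if $v$ is not special},\qquad
\nu_{j\varphi_v-e}(W_0)=0\ \text{ if $v$ is special}.
\end{equation}

\begin{lemma}\label{lem:seq}
Up to $GL(2,\Z)$, a rectifiable curve is obtained from the line by a sequence of mutations, each of which is applied to a curve other than its own binomial curve $\{1+z^k=0\}$.
\end{lemma}

\begin{proof}
Write the birational map as a sequence of mutations followed by a linear map. Regard the curve as a divisorial valuation of the function field. A mutation is an isomorphism between the complements of its binomial curves in the source and the target, and it maps neither of these curves to a curve in the other torus. If the valuation is a curve in every intermediate torus, we are done.

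Otherwise, consider the torus just after the last one in which it is not a curve. There it is a binomial curve. All binomial curves are equivalent under $GL(2,\Z)$. Moreover, substituting $y(1+x)$ for $y$ turns the line into the curve $1+y=0$. So we can replace the beginning of the sequence by this single mutation.
\end{proof}

\section{Almost toric fibrations in dimension six}\label{sec:atf}

\subsection{Base diagrams}

Call a Hamiltonian $T^2$-action on a six-manifold \emph{nodal} if near each non-free orbit it is isomorphic to the action on $Y$ in section \ref{ex}. We give the quotient the smooth structure for which $(m,t,w)$ are coordinates near the marked points. For an action on a subset of $\C^3$, we take $m$ and $t$ to be the actions of the orbits of $k$ and $s$. In particular $m=0$ at the marked points.

\begin{definition}
A \emph{nodal fibration} on an open set $X\subset\C^3$ is a smooth proper map $\Pi:X\to B$ with connected fibers, which is a Lagrangian torus fibration outside a closed one-dimensional submanifold of $B$. The components of this submanifold are the \emph{nodes}.

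Each point of a node must have a neighborhood $V$ with the following properties. There is a nodal action on $\Pi^{-1}(V)$ preserving the fibers, whose moment map descends to a submersion on $V$. The map $\Pi^{-1}(V)/T^2\to V$ is a circle bundle, and it takes the curve of marked points diffeomorphically onto the node.
\end{definition}

Thus near a node the fibration is just a foliation of the reduced surfaces by circles. The monodromy around a node fixes $k$ and $s$, and changes a third basis element by $\pm k$.

\begin{definition}\label{def:diag}
A \emph{base diagram} is a nodal fibration with finitely many nodes, together with a homeomorphism of $B$ onto an open subset of $N^*\otimes\R$, such that:
\begin{itemize}
\item[(i)] Each node has a type $\varphi$, and lies in the half-plane $\R e+\R_{>0}\varphi$. Its \emph{cut} consists of the node and the part of this half-plane in $B$ that the node separates from the \emph{axis} $\R e$.
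\item[(ii)] Away from the cuts, the first homology of the fibers is continuously identified with $N$. The fiber over $x$ has Maslov class $2e$ and action class $x$.
\item[(iii)] The torus acting near a node of type $\varphi$ has lattice $\ker\varphi$, and $k$ generates $K\cap\ker\varphi$.
\end{itemize}
\end{definition}

The half-plane in (i) depends only on the direction of $\varphi$, and it lies in the plane $\{m=0\}$, where $m=x(k)$. Condition (iii) can be read from either side of this plane, because the monodromy across any cut in it preserves $\ker\varphi$. By (ii), the fibers over the axis are monotone.

A base diagram is \emph{straight, of width at most $\eta$}, if $B$ is a ball of some radius $r$ centered at a point $ae$, and the nodes are segments parallel to $e$ at distance at most $\eta r$ from the axis. Its \emph{central fiber} is the fiber over $ae$. The nodes with a given direction are ordered by their distance from the axis.

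\subsection{Nodal slides}

Consider a node $\Gamma$ of type $\varphi$, and a basis $k,s$ of $\ker\varphi$. In the plane of $\Gamma$, the levels of $t=x(s)$ are the lines parallel to $\varphi$. By a \emph{graph} we mean an arc in this plane that meets each level $t\in[t_0,t_1]$ once.

\begin{lemma}\label{lem:slide}
Let $R\subset B$ be the compact region between two disjoint graphs. Suppose that $R$ meets the nodes only in a graph contained in $\Gamma$, and that this graph lies strictly between the two sides of $R$. Let $\Gamma'$ be another smooth graph strictly between the sides, which agrees with $\Gamma$ near $t_0$ and $t_1$.

Then $\Pi$ can be modified over an arbitrarily small neighborhood of $R$ so that $\Gamma\cap R$ is replaced by $\Gamma'$. On each side of the plane, the action classes of the new fibers are still given by the coordinates of the diagram.
\end{lemma}

\begin{proof}
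Let $V$ be a thin neighborhood of $R$. The classes $k$ and $s$ are invariant under the only monodromy in $V$. So their actions $m$ and $t$ generate a nodal action on $\Pi^{-1}(V)$. We choose $V$ so that the levels of $(m,t)$ in it are intervals. Then the reduced surfaces are annuli, foliated by the images of the fibers.

Complete $k,s$ to a basis by a class $l$, and let $A$ be its action. Monodromy changes $A$ by $\pm m$. So if we cut $V$ along the part of the plane on one side of $\Gamma$, then $A$ is single valued, and it is continuous across this cut. In each annulus, $A$ measures the area swept out by the leaves. Hence $(m,t,A)$ are continuous coordinates on $V$. On each side of the plane they are linear functions of the coordinates of the diagram.

In the annulus at level $(0,t)$, push the leaf through the marked point to one side, keeping it fixed near that point, until its area coordinate has the value prescribed by $\Gamma'$. This can be done smoothly in $t$, with no change for $t$ near $t_0$ and $t_1$. Extend these isotopies to a compactly supported isotopy of $\Pi^{-1}(V)/T^2$ that preserves $m$ and $t$ and fixes the marked points. The image of the old foliation defines a new nodal fibration.

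The new area coordinate $A'$ is monotone along each annulus, and it equals $A$ outside a compact set. So $(m,t,A')$ has the same image as $(m,t,A)$. We use these coordinates to identify the new base with $B$.
\end{proof}

If $\Gamma'$ stays in the half-plane of $\Gamma$, the result is again a base diagram, with the same types. We now study what happens when it crosses the axis.

\subsection{Wall-crossing}

The next statement is a version of the wall-crossing formula of Pascaleff and Tonkonog \cite{PT}, and rests on the same local calculation, due to Seidel \cite[Lecture 11]{Se}. We include the argument in the form needed for $\C^3$.

\begin{proposition}\label{prop:wc}
Consider a nodal action on an open subset of $\C^3$, and an annulus in a reduced surface that contains exactly one marked point. Let $\gamma$ and $\gamma'$ be essential circles in the annulus, on opposite sides of the marked point, that cobound zero signed area. Let $L$ and $L'$ be their lifts, and suppose that $L$ is monotone.

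Let $\varphi\in H^1(L;\Z)$ be the primitive class in whose direction the actions change when $\gamma$ moves towards the marked point. Then $L'$ is monotone, and in the positive identification
\[
W_{L'}=\sigma_{\varphi,k}W_L .
\]
\end{proposition}

\begin{proof}
The identification comes from a Lagrangian isotopy, so it preserves the Maslov class. It preserves the actions by the hypothesis on the area. Thus $L'$ is monotone, with the same constant $a$ as $L$.

\emph{The local model.} Action-angle coordinates identify a neighborhood of $L$ with a neighborhood of $L_0\subset Y$, matching $k$, $s$ and $\varphi$. Join $\gamma$ to the marked point by an arc that is radial near both ends. The arc lifts to an invariant Lagrangian solid torus $S$. By the equivariant Weinstein neighborhood theorem, applied to $S$ relative to a collar, the identification extends to a $T^2$-equivariant symplectic embedding of a neighborhood $O$ of $L\cup S$ into $Y$.

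Moving $\gamma'$ in the complement of the marked point, without changing its area, moves $L'$ by a Hamiltonian isotopy. So we may assume that $\gamma'$ is obtained from $\gamma$ by a thin finger move along the arc, past the marked point, together with a small bulge on the other side of $\gamma$. Then $\gamma$ and $\gamma'$ meet in two points and bound two lunes of area $\varepsilon$, which is as small as we like. The torus $L'$ lies in a fixed smaller neighborhood $O'\Subset O$, and in $Y$ it is a torus $L_0'$ as in section \ref{ex}.

\emph{The Floer complex.} Choose rank one $\C^*$ local systems $\rho$ on $L$ and $\rho'$ on $L'$, and make the tori transverse by a very small Hamiltonian perturbation. The Floer differential satisfies \cite{Oh}
\[
d^2=\pm\big(W_L(\rho)-W_{L'}(\rho')\big)\,\mathrm{id},
\]
where the right side comes from bubbling of discs of area $a$.

We may take $O$ to retract onto $L\cup S$, so that $H_1(O)=H_1(L)/\Z k$. Since $k$ has action zero, $\omega|_O$ has a primitive $\lambda'$ that is exact on $L$, and hence on $L'$. The closed form $\lambda-\lambda'$ has periods in $a\Z$. By Stokes' theorem, the area of any Floer strip differs from some $ja$, with $j\geq0$ an integer, by at most $2\varepsilon$. Splitting $d=\sum_j d_j$ accordingly, we get
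\[
d_0^2=0,\qquad d_0d_1+d_1d_0=\pm\big(W_L(\rho)-W_{L'}(\rho')\big)\,\mathrm{id}.
\]
Therefore
\begin{equation}\label{eq:imp}
H(d_0)\neq0\quad\Longrightarrow\quad W_L(\rho)=W_{L'}(\rho').
\end{equation}
The same argument applies to $L_0$ and $L_0'$ in $Y$.

Use the same almost complex structures on $O$ in both settings. By the monotonicity lemma, a holomorphic curve with boundary in $O'$ that leaves $O$ has area at least a constant independent of $\varepsilon$. So for small $\varepsilon$, the differential $d_0$ is the same in $\C^3$ as in $Y$.

\emph{The local calculation.} In $Y$, the group $H(d_0)$ is computed in \cite[Lecture 11]{Se} and \cite[\S4]{PT}, up to the factor $T^*S^1$. We recall what we need. Before the perturbation, the tori intersect cleanly in two $T^2$-orbits. There is one $T^2$-family of strips over the lune without the marked point. There are two families over the other lune, on which $u_1$ or $u_2$ vanishes respectively, and their boundary classes differ by $k$.

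If $\rho$ and $\rho'$ agree on $k$ and $s$, the differential between the homologies of the two orbits is multiplication by the signed sum of these three holonomies. When $\rho(k)\neq\pm1$, the last two do not cancel. So the remaining holonomy of $\rho'$ can be chosen to make the sum vanish, and then $H(d_0)\neq0$.

For this $\rho'$, apply \eqref{eq:imp} in $Y$. By \eqref{eq:model} we get $\rho'(\beta_2)=\rho(\beta_2)(1+\rho(k))$. In other words,
\[
\rho(\beta)=\rho'(\beta)\big(1+\rho'(k)\big)^{\varphi(\beta)}\quad\text{for all }\beta .
\]
Now apply \eqref{eq:imp} in $\C^3$. It shows that $W_{L'}=\sigma_{\varphi,k}W_L$ on a Zariski dense set of local systems.
\end{proof}

\begin{proposition}\label{prop:mut}
For every type $\varphi$ there are constants $\eta_0,c>0$ with the following property. Consider a straight diagram of width at most $\eta<\eta_0$, with central fiber $L$, in which the first node in some direction has type $\varphi$. Let $k$ be a generator of $K\cap\ker\varphi$.

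Then there is a straight diagram of width at most $c\eta$, whose central fiber $L'$ is Lagrangian isotopic to $L$ and satisfies $W_{L'}=\sigma_{\varphi,k}W_L$. Its nodes are as follows.
\begin{itemize}
\item[(a)] The chosen node becomes the first node in the opposite direction, and has type $-\varphi$.
\item[(b)] Any other node, of type $\psi$, has the new type $\psi$ if $\psi(k)\geq0$, and $\psi-\psi(k)\varphi$ if $\psi(k)<0$. The order of these nodes is unchanged.
\end{itemize}
\end{proposition}

\begin{proof}
Since $\varphi|_K$ is primitive, $e(s)=\pm1$, so segments parallel to $e$ are graphs. Let $R$ be a parallelogram in the plane of the node, with two sides parallel to $e$. We choose these sides so that $R$ contains an arc of the node and a neighborhood of $ae$ in the plane, and meets no other node. If $\eta$ is small, we can take $R$ to have length a fixed fraction of the radius $r$, depending only on $\varphi$.

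By Lemma \ref{lem:slide}, we move the middle half of the node to a segment parallel to $e$ just across the axis. Let $L'$ be the new fiber over $ae$. The tori $L$ and $L'$ lift circles with the same area coordinate, on opposite sides of the marked point. So Proposition \ref{prop:wc} applies to them.

Identify $H_1(L')$ with $N$ by the positive identification, and use it to define the coordinates of the new diagram. On the side $m\geq0$ these are the old coordinates. On the side $m\leq0$, the old coordinates correspond to the negative identification. So there the new coordinates are
\[
x\circ T^{-1}=x-x(k)\varphi .
\]
This map fixes the plane $m=0$ pointwise, and in particular it fixes $e$. This gives (a) and (b). Finally we restrict to a ball about $ae$ whose radius is a smaller fixed fraction of $r$.
\end{proof}

\section{Creating nodes}\label{sec:nodes}

\subsection{Isotropic discs}

\begin{lemma}\label{lem:disc}
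Let $Z\subset\C^3$ be a compact set that is a finite union of smooth images of manifolds of dimension at most $3$. Consider an isotropic embedding of $S^1\times[0,\delta]$ that meets $Z$ exactly in $S^1\times\{0\}$, and suppose that this circle has action zero. Then there is an embedded isotropic disc $\Delta$ bounded by the circle, which agrees with the annulus near its boundary and meets $Z$ only there.
\end{lemma}

\begin{proof}
We use the relative h-principle for isotropic immersions; see \cite[Chapters 14 and 16]{EM} or \cite[Chapter 7]{CE}. It says that an isotropic immersion into $\C^3$ given near the boundary of a disc extends over the disc, provided that the boundary has action zero and the differential extends to an injective bundle map with isotropic image. The space of isotropic $2$-frames in $\C^3$ is homotopy equivalent to $U(3)/U(1)$, which is simply connected. So an extension exists.

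Away from a collar, perturb small pieces of the immersion by compactly supported Hamiltonian diffeomorphisms. This keeps it isotropic, and moves any point in any direction. Since $2+2<6$ and $2+3<6$, a generic perturbation is embedded and its interior misses $Z$.
\end{proof}

\subsection{The initial diagram}

\begin{proposition}\label{prop:init}
Let $\mathcal V$ be a finite set of directions, let $q\geq1$, and let $\eta>0$. There is a straight diagram of width at most $\eta$ whose central fiber is a product torus, and whose nodes are as follows. For each $v\in\mathcal V$ there are $q$ nodes in the direction $v$. Their types, in order, are
\[
\varphi_v,\ \varphi_v,\ \dots,\ \varphi_v\quad\text{if $v$ is not special},\qquad
\varphi_v-e,\ \varphi_v,\ \dots,\ \varphi_v\quad\text{if $v$ is special}.
\]
\end{proposition}

\begin{proof}
We start from the standard moment map of $\C^3$, whose image is the closed positive orthant. We write the points of the half-plane of $v$ as $ye+\tau\varphi_v$. The ray $y=0$ lies in the boundary of the orthant.

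\emph{Step 1: nodal trades.} Suppose that $v\in\mathcal V$ is special, say $\varphi_v=(0,0,1)$. On $\{u_3\neq0\}$, the circles $k=(1,-1,0)$ and $s=(0,0,1)$ generate a nodal action, with $t=\pi|u_3|^2$. The standard fibration foliates each reduced plane by the circles $|w|=\mathrm{const}$.

For $t=1$, move this foliation by diffeomorphisms of the plane that depend smoothly on $m$, are supported in the disc of area $3/4$, and are trivial unless $|m|$ is small. Choose them so that, for $m=0$, the leaf through the marked point encloses area $1/2$. Extend the modification to all $t>0$ by the dilations of $\C^3$. The supports for different special directions are disjoint, and they miss the other half-planes of $\mathcal V$.

The area enclosed by a leaf is the action of $\beta_2$ when $m>0$, and of $\beta_1$ when $m<0$. So, over the open orthant, we get a base diagram. It has one node for each special $v\in\mathcal V$, along the ray $\tau=y$, of type $\varphi_v-e$. The centers of the foliations lie over the boundary of the orthant. Near the point $\varphi_v$, they are nondegenerate elliptic singularities of corank one.

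Now let $v\in\mathcal V$ be arbitrary. Near the boundary point $\varphi_v$, the fibration has a \emph{boundary chart}. By this we mean a symplectic chart $T^2\times U\times D$, with $U\subset\R^2$ open and $D\subset\C$ a disc, in which the fibration is the standard moment map $(m,p,\rho)$. This is clear if $v$ is not special, and follows from the elliptic normal form \cite{DM} if it is.

We choose the chart so that $m,p,\rho$ are the actions of a basis $k,l,\beta$ with the following properties. The class $\beta$ is the boundary of $D$, the classes $k$ and $l$ have Maslov index $0$, and $\varphi_v(k)=0$, $\varphi_v(l)=1$. On the half-plane we then have $m=0$, $p=\tau$ and $\rho=y$.

\emph{Step 2: adding a node.} Let $\Theta$ be the union of the segments $[0,\varphi_v]$, $v\in\mathcal V$, and let $Z\subset\C^3$ be its preimage. It is a union of cones over $2$-tori. From now on we keep the fibration only near $Z$. We will extend one segment of $\Theta$ slightly, so that it crosses a new node of type $\varphi_v$.

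Let $b$ be the endpoint of the segment and let $T_b$ be the isotropic $2$-torus over it. In the boundary chart, take an orbit of $k$ in $T_b$ and move it in the direction of increasing $p$. This sweeps out an isotropic annulus, whose circles have action $m=0$. By Lemma \ref{lem:disc}, it extends to an isotropic disc $\Delta$ that meets $Z$ only in its boundary.

Compare this with the following model in $\C^2\times\C$:
\[
T_*=\{\pi|u_1|^2=\pi|u_2|^2=1\}\times\{0\},\qquad
\Delta_*=\{u_2=\bar u_1,\ \pi|u_1|^2\leq1\}\times\{0\}.
\]
Action-angle coordinates identify neighborhoods of $T_*$ and $T_b$. We match $m$ with $\pi|u_1|^2-\pi|u_2|^2$, $p$ with a constant minus $\pi|u_2|^2$, and $\rho$ with $\pi|u_3|^2$. We choose the angles so that a collar of $\Delta_*$ goes to a collar of $\Delta$.

To extend this identification along the discs, we must compare their symplectic normal bundles, which have complex rank one. The factor $D$ frames the normal bundle of $\Delta$ along $\partial\Delta$. Along a $k$-orbit, the tangent bundle of a nearby Lagrangian fiber is homotopic, through Lagrangian subbundles, to the sum of $T\Delta$ and the real line given by this framing. So the winding number of the framing, relative to a trivialization over $\Delta$, is half the Maslov index of $k$. This is zero. Hence the framing extends over $\Delta$, as it does over $\Delta_*$. By the isotropic neighborhood theorem, the identification extends to a symplectic embedding into $\C^3$ of a neighborhood $O_*$ of $T_*\cup\Delta_*$.

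In the $w$-plane of the model, $T_*$ lies over a circle and $\Delta_*$ lies over a radius of that circle. Choose an annulus in a small neighborhood of the circle and the radius, with the following properties. It contains the circle and the point $w=0$ in its interior, and it is foliated by circles that are the standard ones near the given circle. The innermost leaves are dented along the radius, past $w=0$.

Lift this foliation to the levels with $|m|$ and $\rho$ small. This gives a fibration inside $O_*$, which agrees with the old one near $T_b$ and continues it beyond $b$. It is the product of a four-dimensional almost toric fibration with a disc. So it has one node, on which $m=0$ and $p$ is constant. The torus acting near this node has lattice $\Z k+\Z\beta=\ker\varphi_v$. Thus the node is parallel to $e$ and has type $\varphi_v$.

Extend the segment of $\Theta$ a little past the node, and add to $Z$ the preimage of the extension. The new $Z$ still satisfies the hypothesis of Lemma \ref{lem:disc}. The added part meets the old $Z$ only in $T_b$, if the annulus is thin enough, so the fibration is well defined near the new $Z$. At the new endpoint there is again a boundary chart. We repeat this step until each $v\in\mathcal V$ has $q$ nodes.

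The actions identify the base with a neighborhood of $\Theta$ in the closed orthant. Removing the boundary, we obtain a base diagram.

\emph{Step 3: moving the nodes in.} Only now do we choose $a$. We take it so small that the base contains the ball of radius $a/10$ about $ae$, and also all points $ye+\tau\varphi_v$ with $0<y\leq4a$ and $\tau\varphi_v\in\Theta$. Let $\varepsilon>0$ be very small compared with $a$.

First consider the node $\tau=y$ in a special direction. Here $t=y+\tau$, so the node is $\tau=t/2$. Apply Lemma \ref{lem:slide} over $a/4\leq t\leq4a$. We replace the node by a graph that satisfies $\varepsilon\leq\tau\leq t/2$, and is the line $\tau=\varepsilon$ for $a/2\leq t\leq3a$. The new node meets the strip $2a/3\leq y\leq4a/3$ exactly in that line.

For the nodes of type $\varphi_v$ we have $t=y$. We slide them in one at a time, starting with the one nearest the axis. The $j$-th node in each direction is moved to the line $\tau=j\varepsilon$, over an interval of $y$ that contains $[3a/4,5a/4]$. Each slide takes place over the interval on which the previous node is already straight, so it meets no other node.

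None of these modifications touches the axis. So the fiber over $ae$ is still the product torus. Restricting to the ball of radius $a/10$ about $ae$ gives a straight diagram, and its width tends to $0$ with $\varepsilon$.
\end{proof}

\begin{remark}
The nodal trade in Step 1 is necessary. Over a special ray of the standard moment map two circles collapse, so there is no boundary chart. Indeed, a first node of type $(0,0,1)$ would lead to the superpotential $(1+z_1/z_2)(z_2+z_3)$. This has critical points, so it cannot belong to a displaceable torus.
\end{remark}

\section{The exotic tori}\label{sec:tori}

\subsection{Realizing a sequence of mutations}

Consider a straight diagram whose central fiber has superpotential $W$. We call it \emph{adapted} if, in each direction, the types $\varphi_1,\varphi_2,\dots$ of the nodes, taken in order, satisfy
\[
\nu_{\varphi_1+\dots+\varphi_j}(W)=0\qquad\text{for all }j .
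\]
By \eqref{eq:init}, the diagrams of Proposition \ref{prop:init} are adapted.

\begin{lemma}\label{lem:adapt}
In Proposition \ref{prop:mut}, suppose that the diagram is adapted, and that $W=W_L$ is irreducible over $\C$ and not divisible by $1+z^k$. Then the new diagram is adapted, $W'=W_{L'}$ is irreducible, and the mirror curve of $L'$ is the strict transform of that of $L$.
\end{lemma}

\begin{proof}
Since $\nu_\varphi(W)=0$, the Laurent polynomial $W'=\sigma_{\varphi,k}W$ is not divisible by $1+z^k$. As $\sigma_{\varphi,k}$ is an automorphism of the ring localized at $1+z^k$, it follows that $W'$ is irreducible and defines the strict transform.

For $\psi(k)=0$ we have $\sigma_{\psi,k}\sigma_{\varphi,k}=\sigma_{\psi+\varphi,k}$. We use this in the two directions that lie in the plane of the slide. In the direction of $\varphi=\varphi_1$, the new types are $\varphi_2,\varphi_3,\dots$, and
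\[
\nu_{\varphi_2+\dots+\varphi_j}(W')=\nu_{\varphi_1+\dots+\varphi_j}(W)=0 .
\]
In the opposite direction, the new types are $-\varphi$ followed by the old types $\varphi_1',\varphi_2',\dots$. Here $\nu_{-\varphi}(W')=0$, because $W$ is not divisible by $1+z^k$, and
\[
\nu_{-\varphi+\varphi'_1+\dots+\varphi'_j}(W')=\nu_{\varphi'_1+\dots+\varphi'_j}(W)=0 .
\]

In any other direction, let $\psi$ be a partial sum of the old types. All the summands have the same nonzero value on $k$. If $\psi(k)>0$, the types are unchanged, and $\nu_\psi(W')=\nu_\psi(W)=0$ by Lemma \ref{lem:nu}. If $\psi(k)<0$, the new partial sum is $\psi\circ T^{-1}$. By \eqref{eq:T} and Lemma \ref{lem:nu}, applied to $-k$,
\[
\nu_{\psi\circ T^{-1}}(W')=\nu_\psi(\sigma_{\varphi,-k}W)=\nu_\psi(W)=0 . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $(v_1,k_1),\dots,(v_q,k_q)$ be a sequence of mutations leading from the line to $C$, as in Lemma \ref{lem:seq}.

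In Proposition \ref{prop:mut}(b), the directions of the nodes change by a bijection that depends only on the direction $v$ of the chosen node and on $k$. Let $P_i$ be this bijection for $(v_i,k_i)$, and set
\[
\mathcal V=\{(P_{i-1}\circ\dots\circ P_1)^{-1}(v_i)\ :\ 1\leq i\leq q\}.
\]
Take the diagram of Proposition \ref{prop:init} with $q$ nodes in each direction of $\mathcal V$. It is adapted, and its central fiber has the line as its mirror curve.

We now apply Proposition \ref{prop:mut} $q$ times. At the $i$-th step we slide the first node in the direction $v_i$. There is such a node, since $q$ nodes were provided for this direction and at most $i-1$ of them have crossed the axis. The types that occur do not depend on the width of the initial diagram. So we can choose that width small enough for all $q$ steps to be possible.

By Lemma \ref{lem:seq}, the current mirror curve is never the binomial curve of the next mutation. So Lemma \ref{lem:adapt} applies at each step. The final central fiber is monotone and Lagrangian isotopic to the product torus. Its superpotential is irreducible and its mirror curve is $C$, in a suitable basis of $K$.

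A symplectomorphism between two such tori preserves their Maslov classes and their superpotentials. It therefore induces an element of $GL(2,\Z)$ taking one mirror curve to the other.
\end{proof}

\subsection{Newton polygons with many sides}

\begin{proof}[Proof of Corollary \ref{cor}]
The line gives $d=3$. Suppose that $W$ defines a rectifiable curve and that its Newton polygon has $d$ sides. Choose a direction $v$ that is not constant on any side, and lift it to a type $\varphi$ whose minimum on the polygon is $0$. Write $W=\sum_{j=0}^J W_j$ according to the value of $\varphi$. Then the terms with $j=0$ and $j=J$ are monomials, and $J\geq1$. The polynomial
\[
W'=\sigma_{\varphi,k}W=\sum_{j=0}^J W_j(1+z^k)^j
\]
is not divisible by $1+z^k$, so it defines a rectifiable curve.

The support of $W_j$ lies in a line parallel to $k$. Multiplication by $(1+z^k)^j$ fixes one end of this support and moves the other end by $jk$. So one of the two chains of sides joining the bottom vertex to the top vertex is unchanged, and the other is sheared. The top vertex becomes a new side. Hence the Newton polygon of $W'$ has $d+1$ sides, and Theorem \ref{main} applies.

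Finally, the product of a monotone torus $L\subset\R^6$ with $n-3$ circles of area $a$ is monotone. Its superpotential is $W_L+z_4+\dots+z_n$.
\end{proof}

The example in the introduction is the first step of this induction, with $\varphi=(2,1,0)$ and $k=(1,-2,1)$.

\section{Prediction for all monotone tori in $\R^6$}\label{sec:pred}

\begin{remark}\label{rem:opt}
Suppose that $L$ is obtained from a product torus by any sequence of the modifications in Proposition \ref{prop:wc} and Hamiltonian isotopies. At each step, a component of the new mirror curve is either a binomial curve or the strict transform of an old component. Binomial curves are rectifiable. So every component of the mirror curve of $L$ is rectifiable. Together with Theorem \ref{main}, this shows that an irreducible curve is the mirror curve of such a torus if and only if it is rectifiable.
\end{remark}

An arbitrary monotone torus in $\R^6$ is displaceable, so its superpotential has no critical points and its mirror curve is smooth. This condition is much weaker than rectifiability. We expect that the list in Theorem \ref{main} is nevertheless complete, although the methods of this paper do not show it.

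\begin{conjecture}
If the mirror curve of a monotone Lagrangian torus in $\R^6$ is irreducible, then it is rectifiable.
\end{conjecture}

\end{document}
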